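\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,hyperref}
\usepackage[margin=2cm]{geometry}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\sig}{\sigma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
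\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title[]{Edgeworth expansions and local limit theorems for partially hyperbolic homogeneous systems and their applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove the local limit theorem and non-uniform Edgeworth expansions for exponentially mixing affine maps of finite volume homogeneous spaces. These include all ergodic automorphisms of tori and nilmanifolds, and diagonal translations on the space of lattices. No spectral gap for transfer operators is used. An observable of class $C^\al$, $0<\al<2$, has expansions of every order $r<\frac{2+\al}{2-\al}$, and a $C^2$ observable has expansions of all orders. The only obstruction is cohomological. For tori, nilmanifolds and simple groups of higher rank it reduces to the vanishing of the variance, so that no aperiodicity or Cram\'er condition is needed. We also show that the exponent $\frac{2+\al}{2-\al}$ is optimal. The examples which prove this give, for every $\al<2$, a mixing volume preserving Anosov flow of class $C^\al$ which is not exponentially mixing. Thus the Bowen--Ruelle conjecture fails in every regularity below $C^2$.
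\end{abstract}

\section{Introduction}

\subsection{Berry--Esseen theorems and Edgeworth expansions}
Let $T$ preserve a probability measure $\mu$, let $f$ be a real function with zero mean, and put $S_n=\sum_{j=0}^{n-1}f\circ T^j$. Suppose that $\sig^2=\lim n^{-1}\Var(S_n)$ is positive, and let $F_n$ be the distribution function of $W_n=S_n/(\sig\sqrt n)$. Write $\Phi$ and $\varphi$ for the standard normal distribution function and density. The central limit theorem (CLT) says that $F_n\to\Phi$, and the Berry--Esseen theorem bounds the error by $O(n^{-1/2})$. An Edgeworth expansion of order $r$ replaces $\Phi$ by
\begin{equation}\label{Psi}
\Psi_{r,n}(x)=\Phi(x)+\varphi(x)\sum_{j=1}^rn^{-j/2}H_j(x),
\end{equation}
where the $H_j$ are polynomials, and has error $o(n^{-r/2})$. It is called non-uniform if the error carries a factor $(1+|x|)^{-s}$. The expansion of order one already implies the local limit theorem (LLT).

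For independent summands the theory goes back to Cram\'er and Esseen, see \cite{Pet}. For Markov chains and chaotic maps it was developed in \cite{Nag,CP,HP,FL,FP}. Dolgopyat and Hafouta \cite{DH} found the exact range $r<\frac{1+\al}{1-\al}$ for $\al$-H\"older functionals of elliptic Markov chains on manifolds. Hafouta \cite{Haf}, whose paper is our starting point, obtained non-uniform expansions for such chains, for random matrix products and for several classes of maps. Recently Castorrini and Fernando \cite{CF} treated a class of partially hyperbolic systems by means of a Dolgopyat inequality. All these results come from spectral information on twisted transfer operators.

Such information is missing for most of the classical partially hyperbolic systems, which have a neutral direction. For ergodic toral automorphisms the CLT is due to Leonov \cite{Leo}. Invariance principles and extensions to other homogeneous and partially hyperbolic systems were proved in \cite{LB1,LB2,DolPH,GS,BG}, mostly by martingale and moment methods. Le Borgne and P\`ene \cite{LBP} reached the Berry--Esseen rate for several of these systems. These methods control $\bbE[e^{itS_n}]$ only for small $t$. As far as we know, the LLT and the first order expansion were open even for trigonometric polynomials over non-hyperbolic ergodic automorphisms of $\bbT^4$.

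\subsection{Main results: expansions without a spectral gap}
We treat all exponentially mixing affine maps of finite volume homogeneous spaces. The result is simplest for the following systems:
\begin{itemize}
\item[(a)] ergodic automorphisms of tori;
\item[(b)] ergodic automorphisms of compact nilmanifolds;
\item[(c)] translations $x\mapsto ax$ on $G/\Gamma$, where $G$ is a connected simple Lie group with finite center and real rank at least two, $\Gamma$ is any lattice, and $\Ad(a)$ has an eigenvalue off the unit circle.
\end{itemize}
For these, \emph{every} $f\in C^\al$ with $\sig>0$ has non-uniform expansions of all orders below
$$
r(\al)=\frac{2+\al}{2-\al},\qquad 0<\al\leq2,\quad r(2)=\infty.
$$
Since $r(\al)>1$, the first order expansion holds for every H\"older observable with $\sig>0$. For other homogeneous systems, such as time one maps of geodesic flows on hyperbolic manifolds, one excludes a space of observables which is finite dimensional modulo those of zero variance. The number $r(\al)$ cannot be increased, already for hyperbolic automorphisms of $\bbT^2$. In particular, and in contrast with \cite{DH,Haf}, Lipschitz observables need not have expansions of all orders. Our proofs use the homogeneous structure, and nonlinear partially hyperbolic maps are not covered.

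\subsection{Applications}
\subsubsection{\textbf{Local limit theorems}}
We obtain the mixing LLT (in the terminology of \cite{DN}) for H\"older observables. We also obtain the LLT on intervals of length $n^{-a}$ for all $a<\frac\al{2-\al}$.

\subsubsection{\textbf{Expectations and transport distances}}
As in \cite{Haf}, the weight $(1+|x|)^{-s}$ gives expansions in $L^p(dx)$, expansions of $\bbE[h(W_n)]$, and expansions in transport distances.

\subsubsection{\textbf{The Bowen--Ruelle conjecture}}
This conjecture, which originates in \cite{BR}, predicts that mixing Anosov flows mix exponentially fast. Its analogue for Axiom A flows is false \cite{Rue}. Exponential mixing is known for non-integrable flows with regular foliations \cite{DolAn,BW} and for contact flows \cite{Liv}. Tsujii and Zhang \cite{TZ} proved the conjecture for $C^\infty$ flows in dimension three. Our optimality examples show that some smoothness is necessary in their theorem: it fails for volume preserving flows of class $C^\al$, for every $\al<2$. We make no claim about $C^2$ flows.

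\subsection{The method}
If $\bbE[e^{itS_n}]$ is not tiny, then exponential mixing produces an approximate solution of $g\circ T=ce^{itf}g$. We differentiate the phase of $g$ at a scale depending on $t$, and in the limit we obtain a closed $1$-form.

Approximate eigenfunctions as the obstruction to decay go back to Dolgopyat \cite{DolPrev}, and our first step can be seen as a quantitative relative of Rudolph's theorem on isometric extensions \cite{Rud}. Averaging along stable leaves is a standard device, see \cite{KM,LB1}. For small $t$ we use cumulants as in \cite{SS,BG}. The optimality examples are an invertible counterpart of the Cantor function examples of \cite{DH}.

\section{Main results}\label{Main}
Let $G$ be a connected Lie group of dimension $d$, with a norm on its Lie algebra $\fg$. Let $\Gamma$ be a lattice and $\mu$ the Haar probability measure on $\cX=G/\Gamma$. Let $T$ be an affine diffeomorphism of $\cX$. It preserves $\mu$, and
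$$
T(e^Vx)=e^{AV}Tx,\qquad V\in\fg,
$$
for an automorphism $A$ of $\fg$. Let $\fg_\la$ be the sum of the generalized eigenspaces of $A$ with eigenvalues of modulus $e^\la$. Then
\begin{equation}\label{growth}
\|A^j|_{\fg_\la}\|\leq C(1+|j|)^de^{\la j},\qquad j\in\bbZ.
\end{equation}
Let $\fg^s,\fg^{cs},\fg^{cu},\fg^u$ be the sums of the $\fg_\la$ over $\la<0$, $\la\leq0$, $\la\geq0$ and $\la>0$. They are subalgebras.

For functions $u,v$ on $\cX$ we write
$$
u^V(x)=u(e^Vx),\quad \nabla_Vu=u^V-u,\quad Vu=\tfrac{d}{ds}u^{sV}\big|_{s=0},\quad \ip uv=\int uv\,d\mu .
$$
Thus $\nabla_V(u\circ T^j)=(\nabla_{A^jV}u)\circ T^j$ and $\ip{\nabla_Vu}v=\ip u{\nabla_{-V}v}$. For $0<\ga\leq1$ put
$$
\|u\|_{C^\ga}=\|u\|_\infty+\sup_{V\neq0}|V|^{-\ga}\|\nabla_Vu\|_\infty,
$$
and let $|u|_\ga$ be the same expression with $L^2$ norms. For $1<\al\leq2$ we say that $f\in C^\al$ if $f$ is bounded and $Vf\in C^{\al-1}$ for all $V$. (So $C^1$ and $C^2$ stand for Lipschitz and $C^{1,1}$.) Let $\|u\|_{H^k}$ be the $L^2$ Sobolev norm defined by derivatives along $\fg$ of order at most $k$.

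\begin{assumption}\label{Mix}
There are $k,C$ and $\theta<1$ such that $|\Cov(u,v\circ T^j)|\leq C\theta^{|j|}\|u\|_{H^k}\|v\|_{H^k}$ for all $u,v\in H^k$ and $j\in\bbZ$.
\end{assumption}

This assumption is in force throughout. The constants $C$ and $\theta<1$ may change from line to line. Mollifying $u$ at scale $\ve$ changes it by $O(\ve^\ga|u|_\ga)$ in $L^2$, and gives a function with $H^k$ norm $O(\ve^{-k}\|u\|_2)$. Hence, for every $\ga\in(0,1]$,
\begin{equation}\label{mix}
|\Cov(u,v\circ T^j)|\leq C\theta^{|j|}|u|_\ga|v|_\ga .
\end{equation}

Fix $0<\al\leq2$ and a real $f\in C^\al$ with zero mean, and put $\ga=\min(\al,1)$. By a \emph{test function} we mean a constant plus an element of $C_c^\infty(\cX)$. A \emph{tempered distribution} is a linear functional on test functions which is continuous in some $H^k$ norm. By \eqref{mix}, the series
$$
D^+=-\sum_{j\geq0}f\circ T^j,\qquad D^-=\sum_{j\geq1}f\circ T^{-j},\qquad D=D^--D^+=\sum_{j\in\bbZ}f\circ T^j
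$$
define tempered distributions, which are continuous in each of the norms $|\cdot|_{\ga'}$. Moreover $\sig^2=\ip Df$. Let $\omega_f$ be the $1$-form with distributional coefficients given by
$$
\omega_f(V)=VD\ \text{ for }V\in\fg^u,\qquad \omega_f(V)=0\ \text{ for }V\in\fg^{cs}.
$$

\begin{definition}
The observable $f$ is \emph{exceptional} if $\omega_f$ is closed.
\end{definition}

\begin{proposition}\label{Exc}
If $\sig=0$ then $f$ is exceptional. On exceptional observables, $f\mapsto[\omega_f]$ is a linear map into the $T$-invariant part of $H^1(\cX;\bbR)$, and its kernel is $\{f:\sig=0\}$. In particular, if $1$ is not an eigenvalue of $T^*$ on $H^1(\cX;\bbR)$, then $f$ is exceptional if and only if $\sig=0$.
\end{proposition}

We can now state the main theorem.

\begin{theorem}\label{Edge}
Let Assumption \ref{Mix} hold and let $f\in C^\al$ be non-exceptional. Then there are polynomials $H_j$ with the following property. For every integer $r\geq0$, every $s\geq0$, and every $0<q\leq r+1$ with $q<r(\al)$, there is $C$ such that
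$$
|F_n(x)-\Psi_{r,n}(x)|\leq Cn^{-q/2}(1+|x|)^{-s}\qquad\text{for all }n\geq1,\ x\in\bbR .
$$
\end{theorem}

\begin{corollary}\label{Three}
For the systems \emph{(a)}, \emph{(b)} and \emph{(c)}, Assumption \ref{Mix} holds and every $f\in C^\al$ with $\sig>0$ is non-exceptional.
\end{corollary}

Theorem \ref{Edge} rests on the following estimate, which takes the place of the operator bounds used in \cite{Haf}.

\begin{theorem}\label{High}
Let $f\in C^\al$ be non-exceptional and let $\ve,K>0$. For all large $n$ and all $u,v$ with $\|u\|_{C^\ga},\|v\|_{C^\ga}\leq1$, we have
$$
\left|\bbE\left[u\,e^{itS_n}\,v\circ T^n\right]\right|\leq n^{-K}
$$
whenever
\begin{equation}\label{range}
0<|t|\leq n^K\quad\text{and}\quad\min\left(t^2,|t|^{1-2/\al}\right)\geq n^{\ve-1}.
\end{equation}
\end{theorem}

\subsection{Local limit theorems}
\begin{corollary}\label{LLT}
Let $f\in C^\al$ be non-exceptional. The following limits hold uniformly in $x\in\bbR$.

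(i) For every bounded interval $I$ and all $u,v\in C^\ga$,
$$
\sig\sqrt n\,\bbE\left[u\,\mathbf 1_{I}(S_n-x)\,v\circ T^n\right]-|I|\,\varphi\Big(\frac x{\sig\sqrt n}\Big)\mu(u)\mu(v)\to0 .
$$

(ii) If $0\leq a<\frac\al{2-\al}$, then $\sig n^{a+1/2}\mu(x<S_n\leq x+n^{-a})-\varphi\big(x/(\sig\sqrt n)\big)\to0$.
\end{corollary}

\subsection{Expansions of expectations and in transport distances}
\begin{corollary}\label{Transp}
Let $f,r,q$ be as in Theorem \ref{Edge}, and let $p\geq1$. Then $\|F_n-\Psi_{r,n}\|_{L^p(dx)}=O(n^{-q/2})$. If $h$ is locally absolutely continuous and $h'$ has polynomial growth, then $\bbE[h(W_n)]=\int h\,d\Psi_{r,n}+O(n^{-q/2})$. The transport distance of order $p$ between $dF_n$ and $d\Psi_{r,n}$, in the sense of \cite{Bob}, is $O(n^{-q/(2p)})$.
\end{corollary}

\subsection{Optimality and the Bowen--Ruelle conjecture}
\begin{theorem}\label{Sharp}
For a dense set of $\al\in(0,2)$ there are a hyperbolic automorphism of $\bbT^2$, an observable $f\in C^\al$ with $\sig>0$, and $c>0$, such that $F_n$ has a jump of size at least $cn^{-r(\al)/2}$ for infinitely many $n$.
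\end{theorem}

Since $r(\cdot)$ is continuous, it follows that for every $\al<2$ the conclusion of Theorem \ref{Edge} is false in general when $q>r(\al)$. We do not decide the endpoint $q=r(\al)$.

\begin{theorem}\label{Flow}
For every $\al\in(1,2)$ there is a $C^\al$ vector field on a closed three dimensional manifold whose flow $\cT^\tau$ is Anosov, preserves a volume with positive $C^\al$ density, and is mixing, but for which there are no $k,C$ and $c>0$ with
$$
|\Cov(u,v\circ\cT^\tau)|\leq Ce^{-c\tau}\|u\|_{C^k}\|v\|_{C^k}\qquad\text{for all smooth }u,v\text{ and }\tau>0.
$$
\end{theorem}

\section{Reduction to high frequencies: proof of Theorem \ref{Edge} relying on Theorem \ref{High}}

\subsection{Averaging along stable leaves}
Let $\|u\|_{cu}$ and $\|u\|_{cs}$ be defined like $\|u\|_{C^\ga}$, with $V$ restricted to $\fg^{cu}$ and $\fg^{cs}$ respectively. Fix an even smooth probability density $w$ supported in the unit ball of $\fg^s$, and let $w_\ve$ be its rescaling to the ball of radius $\ve$. For small $\ve$ put
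$$
P^s_\ve u=\int_{\fg^s}u^Yw_\ve(Y)\,dY .
$$
This is a self-adjoint contraction of $L^2$ which preserves the mean. We define $P^u_\ve$ in the same way. When $\ve$ is a fixed small number we omit it.

\begin{lemma}\label{Smooth}
We have $\|P^s_\ve u\|_{C^\ga}\leq C\ve^{-1}\|u\|_{cu}$. Moreover, $\|P_\ve^s(u^Z)-P_\ve^su\|_\infty\leq C\ve^{-1}|Z|\,\|u\|_\infty$ for $Z\in\fg^s$. The same holds with stable and unstable exchanged.
\end{lemma}

\begin{proof}
It suffices to consider small displacements. For small $Y\in\fg^s$ and $V\in\fg$ write $e^Ye^V=e^We^{Y'}$, where $W\in\fg^{cu}$ and $Y'\in\fg^s$ are smooth functions of $(Y,V)$. Then
\begin{equation}\label{formula}
(P^s_\ve u)(e^Vx)=\int u(e^We^{Y'}x)\,w_\ve(Y)\,dY .
\end{equation}
Since $W=O(|V|)$, deleting $e^W$ costs $O(\|u\|_{cu}|V|^\ga)$. The map $Y\mapsto Y'$ is $O(|V|)$-close to the identity in $C^1$. So it moves the measure $w_\ve(Y)dY$ by $O(|V|/\ve)$ in total variation. This proves the first bound. The second follows in the same way from $e^Ze^Y=e^{Y''}$ with $Y''\in\fg^s$.
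\end{proof}

\begin{lemma}\label{PF}
For $j\geq0$ we have $|\Cov(u,v\circ T^j)|\leq C\theta^j\|u\|_{cu}\|v\|_{cs}$.
\end{lemma}

\begin{proof}
Let both norms equal $1$. Replacing $u$ by $P^su$ changes the covariance by $\ip u{(I-P^s)(v\circ T^j)}$, which is $O(\theta^j)$ by \eqref{growth}. Replacing then $v$ by $P^uv$ changes it by $\ip{(I-P^u)((P^su)\circ T^{-j})}v=O(\theta^j)$. By Lemma \ref{Smooth}, we can apply \eqref{mix} to $P^su$ and $P^uv$.
\end{proof}

\subsection{Cumulants and small frequencies}
Let $\kappa_p(S_n)$ be the $p$-th cumulant of $S_n$.

\begin{lemma}\label{Cum}
There is $C$ such that $|\kappa_p(S_n)|\leq np^{Cp}$ for all $p\geq2$ and all $n$. For each fixed $p$ we have $\kappa_p(S_n)=a_pn+b_p+O(\theta_p^n)$, with $\theta_p<1$ and $a_2=\sig^2$.
\end{lemma}

\begin{proof}
Take times $j_1\leq\dots\leq j_p$, and split them into two groups at their largest gap, of length $b$. Consider a product of some of the $f\circ T^{j_i}$ from the first group, and shift time so that this group ends at $0$. By \eqref{growth} the product has $\|\cdot\|_{cu}$ norm at most $C^p(1+pb)^d$. The symmetric statement holds for the second group. By Lemma \ref{PF}, every joint moment factors over the two groups up to an error $C^p(1+pb)^{2d}\theta^b$.

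The joint cumulant is a sum of at most $p^p$ products of moments, with coefficients at most $p!$. It vanishes if the moments factor exactly. Hence it is at most $p^{Cp}\theta^{b/2}$ in absolute value. There are at most $np!(b+1)^p$ tuples in $[0,n)^p$ with largest gap $b$, and summing over $b$ gives the first claim. For the second, note that a pattern of times of diameter $m$ occurs $(n-m)_+$ times in $[0,n)^p$, and that $b\geq m/p$.
\end{proof}

\begin{lemma}\label{Low}
There is $c\in(0,1/8)$ such that for every fixed $R\geq2$, uniformly in $|t|\leq n^{c-1/2}$,
$$
\bbE[e^{itS_n}]=\exp\Big(\sum_{p=2}^R\kappa_p(S_n)\frac{(it)^p}{p!}+O(n|t|^{R+1})\Big)+O(e^{-n^c}).
$$
\end{lemma}

\begin{proof}
Put $t_0=n^{c-1/2}$, $N=2\lceil n^{3c}\rceil$ and $\Lambda_n(z)=\sum_{p=2}^N\kappa_p(S_n)z^p/p!$. Let $|z|\leq et_0$, with $c$ small and $n$ large. Then the numbers $p^{Cp}|z|^p$, $p\leq N$, decrease at least by half at each step. So the terms with $p>R$ contribute $O(n|z|^{R+1})$, and $|\Lambda_n(z)|\leq Cn^{2c}$.

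By Cauchy's estimate, the Taylor coefficients $c_p$ of $e^{\Lambda_n}$ satisfy $|c_p|t_0^p\leq\exp(Cn^{2c}-p)$. For $p\leq N$ we have $c_p=\bbE[S_n^p]/p!$. Since $N$ is even, Taylor's formula gives $|\bbE[e^{itS_n}]-\sum_{p<N}c_p(it)^p|\leq c_N|t|^N$. Therefore $|\bbE[e^{itS_n}]-e^{\Lambda_n(it)}|\leq C\exp(Cn^{2c}-N)$.
\end{proof}

\subsection{Proof of Theorem \ref{Edge}}
By Proposition \ref{Exc} we have $\sig>0$. Choose a finite $q'$ with $\max(q,1)<q'<r(\al)$, and an integer $R\geq\max(r,q')$. Insert the asymptotics of Lemma \ref{Cum} into Lemma \ref{Low}, applied with $R+2$, and expand the exponential in powers of $n^{-1/2}$. For $|\xi|\leq\sig n^c$ this gives
\begin{equation}\label{char}
\bbE[e^{i\xi W_n}]=e^{-\xi^2/2}\Big(1+\sum_{j=1}^Rn^{-j/2}Q_j(i\xi)\Big)+O\big(n^{-(R+1)/2}|\xi|e^{-\xi^2/4}\big)+O(e^{-n^c}).
\end{equation}
Here the $Q_j$ are real polynomials which vanish at $0$ and do not depend on $n$ or $R$. Define $H_j$ by requiring that $(\varphi H_j)'$ has Fourier transform $e^{-\xi^2/2}Q_j(i\xi)$.

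Let $\Delta_n(\xi)$ be the difference of the Fourier transforms of $dF_n$ and $d\Psi_{R,n}$. Esseen's inequality \cite[Ch.~V]{Pet} gives
$$
\sup_x|F_n(x)-\Psi_{R,n}(x)|\leq C\int_{|\xi|\leq n^{q'/2}}\frac{|\Delta_n(\xi)|}{|\xi|}\,d\xi+Cn^{-q'/2}.
$$
For $|\xi|\leq n^{-R}$ use $\Delta_n(\xi)=O(|\xi|)$. For $n^{-R}\leq|\xi|\leq\sig n^c$ use \eqref{char}. In the remaining range, $t=\xi/(\sig\sqrt n)$ satisfies $n^{c-1/2}\leq|t|\leq Cn^{(q'-1)/2}$. The inequality $q'<r(\al)$ is equivalent to $\frac{q'-1}2(\frac2\al-1)<1$. So \eqref{range} holds for some $\ve>0$ and all large $K$, and Theorem \ref{High} applies. We conclude that $\sup|F_n-\Psi_{R,n}|=O(n^{-q'/2})$.

By Lemma \ref{Cum}, each moment of $W_n$ is bounded in $n$. Hence also $|F_n(x)-\Psi_{R,n}(x)|\leq C_p(1+|x|)^{-p}$ for every $p$. Take the geometric mean of the two bounds, with weights $q/q'$ and $1-q/q'$. For large $p$ it is $O(n^{-q/2}(1+|x|)^{-s})$. The terms of $\Psi_{R,n}$ with $j>r$ obey the same bound, since $q\leq r+1$. \qed

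\subsection{Proof of Corollaries \ref{LLT} and \ref{Transp}}
For Corollary \ref{LLT}(ii), apply Theorem \ref{Edge} with $1+2a<q<r(\al)$ at both ends of the interval.

For part (i) let $\ell=\lceil\log^2n\rceil$ and $|t|\leq n^{c-1/2}$. Delete the first and last $\ell$ terms of $S_n$, apply Lemma \ref{PF} twice, and restore the deleted terms. This gives
$$
\bbE[u\,e^{itS_n}v\circ T^n]=\mu(u)\mu(v)\bbE[e^{itS_n}]+O(\ell|t|+n^{-1}).
$$
The integral of the error over this range of $t$ is $o(n^{-1/2})$. By \eqref{char}, Theorem \ref{High} and Fourier inversion, (i) holds when $\mathbf 1_I$ is replaced by an integrable function $h$ with compactly supported Fourier transform, and $|I|$ by $\int h$. We may assume that $u,v\geq0$. Since $\mathbf 1_I$ lies between two such functions with arbitrarily close integrals, (i) follows.

Corollary \ref{Transp} follows from Theorem \ref{Edge} with large $s$, as in \cite{Haf}. The first claim is immediate, and the second is an integration by parts. For the third, the transport distance of order $p$ is at most $\int|F_n-\Psi_{r,n}|^{1/p}dx$ by \cite[Corollary 3.2]{Bob}. \qed

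\section{Proof of Theorem \ref{High}}
Suppose that the theorem fails. Then along a sequence $n\to\infty$ there are $t,u,v$, depending on $n$, which satisfy its hypotheses and
\begin{equation}\label{big}
|\bbE[u\,e^{itS_n}v\circ T^n]|>n^{-K}.
\end{equation}
We will show that $f$ is exceptional.

Put $\ell=\lceil\log^2n\rceil$. We write $a\lesssim b$ if $a\leq C(\log n)^Cb$ with $C$ independent of $n$. We use three terms:
\begin{itemize}
\item a set is \emph{small} if its measure is $\lesssim1/n$;
\item a function is \emph{tame} if its $C^\ga$ norm is at most $n^{O(1)}$;
\item a quantity is \emph{negligible} if it is $O(n^{-p})$ for all $p$.
\end{itemize}
By \eqref{mix}, the covariance of two tame functions at time distance $\ell$ is negligible. Expanding $\Var(h\circ T^{-\ell}-h')$, we obtain
\begin{equation}\label{obs}
h,h'\text{ tame and }\ \|h\circ T^{-\ell}-h'\|_2^2\lesssim1/n\quad\Longrightarrow\quad\Var(h)\lesssim1/n .
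\end{equation}

\subsection{Construction of an approximate eigenfunction}
\begin{proposition}\label{Eigen}
There is a tame function $g$ with $|g|\leq1$, and $|g|=1$ outside a small set, whose argument $\Theta$ satisfies
\begin{equation}\label{eigen}
\Theta\circ T=\Theta+tf+\eta+\mathrm{const}\pmod{2\pi},\qquad|\eta|\leq\pi,\quad\|\eta\|_2^2\lesssim1/n .
\end{equation}
(Where $g=0$ we set $\Theta=0$.)
\end{proposition}

\begin{proof}
Consider the unitary operator $\cL h=(e^{itf}h)\circ T^{-1}$. Put
$$
\delta=n^{-(2K+3)/\ga},\qquad P=P^s_\delta,\qquad g_k=P\cL^ku\quad(0\leq k\leq n).
$$
By \eqref{growth} we have $\|\cL^ku\|_{cu}\leq n^{O(1)}$. So the $g_k$ are tame, by Lemma \ref{Smooth}. The expectation in \eqref{big} equals $\ip{\cL^nu}v=\ip{g_n}v+O(\delta^\ga)$. Hence $\|g_n\|_2\geq n^{-K}/2$.

Let $|h|\leq1$, and let $Y\in\fg^s$ with $|Y|\leq\delta$. The functions $\cL^\ell(h^Y)$ and $(\cL^\ell h)^{A^\ell Y}$ differ only by a phase, of size at most $C|t|\sum_{j\geq0}|A^jY|^\ga\leq Cn^{-K-3}$. After applying $P$, the translation by $A^\ell Y$ has a negligible effect, by Lemma \ref{Smooth}. Averaging over $Y$ with $h=\cL^ku$ gives
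\begin{equation}\label{step}
\|g_{k+\ell}-P\cL^\ell g_k\|_\infty\leq Cn^{-K-3}.
\end{equation}
In particular $\|g_{k+\ell}\|_2\leq\|g_k\|_2+Cn^{-K-3}$, so $\|g_k\|_2\geq n^{-K}/4$ for all $k\equiv n\pmod\ell$. The $\lfloor n/\ell\rfloor$ ratios $\|g_{k+\ell}\|_2/\|g_k\|_2$ along this progression have product at least $n^{-K}/2$. So one of them is at least $1-C\ell^2/n$. For that $k$ put
$$
h=g_k/\|g_k\|_2,\qquad h'=Pg_{k+\ell}/\|g_k\|_2 .
$$
Both functions are tame. Since $P$ is a self-adjoint contraction, \eqref{step} gives
$$
\|\cL^\ell h-P^2\cL^\ell h\|_2^2\leq1-\|P\cL^\ell h\|_2^2\lesssim1/n,\qquad\text{and hence}\qquad\|\cL^\ell h-h'\|_2^2\lesssim1/n .
$$

We have $|\cL^\ell h|=|h|\circ T^{-\ell}$, so \eqref{obs} gives $\Var(|h|)\lesssim1/n$. Since $\|h\|_2=1$, the set $\{|h|<1/2\}$ is small. The map $N(z)=z/\max(|z|,1/2)$ is Lipschitz and commutes with rotations. Therefore $g=N(h)$ and $g'=N(h')$ are tame and bounded by $1$, we have $|g|=1$ outside a small set, and $\|\cL^\ell g-g'\|_2^2\lesssim1/n$. It follows that
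$$
(\bar g\,\cL g)\circ T^{-\ell}=\overline{\cL^\ell g}\;\cL(\cL^\ell g)
$$
is at squared $L^2$ distance $\lesssim1/n$ from the tame function $\overline{g'}\,\cL g'$. By \eqref{obs}, $\Var(\bar g\,\cL g)\lesssim1/n$. Finally, $(\bar g\,\cL g)\circ T=e^{itf}g\;\overline{g\circ T}$ has modulus $1$ outside a small set. This gives \eqref{eigen}.
\end{proof}

\subsection{Differentiating the phase}
We work at the scale
$$
\rho=n^{-\ve/2}\min(1,|t|^{-2/\al}).
$$
By \eqref{range},
\begin{equation}\label{scales}
|t|\rho^{\al/2}\leq n^{-\ve\al/4},\qquad|t|\rho\geq n^{\ve/2-1},\qquad|t|\geq n^{(\ve-1)/2}.
\end{equation}
The first inequality will keep phase increments from winding around the circle. The other two will allow us to ignore small sets and the error $\eta$.

Put $U^+=-\sum_{j=0}^{\ell-1}(tf+\eta)\circ T^j$ and $U^-=\sum_{j=1}^{\ell}(tf+\eta)\circ T^{-j}$. Iterating \eqref{eigen} gives, for all $V$,
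\begin{equation}\label{iter}
\nabla_V\Theta=(\nabla_{A^{\pm\ell}V}\Theta)\circ T^{\pm\ell}+\nabla_VU^\pm\pmod{2\pi}.
\end{equation}
We use the upper sign for $V\in\fg^{cs}$ and the lower sign for $V\in\fg^{cu}$. Suppose in addition that $|V|\lesssim\rho$. Then $|A^{\pm\ell}V|\lesssim\rho$. The contribution of $f$ to $\nabla_VU^\pm$ is $\lesssim|t|\rho^\ga$, which tends to $0$ because $\ga\geq\al/2$. Applying Chebyshev's inequality to $\eta$, we get
\begin{equation}\label{Usmall}
\|\nabla_VU^\pm\|_\infty\lesssim1,\qquad|\nabla_VU^\pm|\leq1/100\ \text{ outside a small set}.
\end{equation}

\begin{lemma}\label{Lift}
Let $V\in\fg$ with $|V|\lesssim\rho$. There is $\psi_V:\cX\to(-\pi,\pi]$ such that $\psi_V-\nabla_V\Theta$ is constant modulo $2\pi$. Outside a small set, $|\psi_V|\leq1/10$ and $\psi_V$ agrees with a tame function bounded by $\pi$.
\end{lemma}

\begin{proof}
The function $h_V=g^V\bar g$ is tame, and it equals $e^{i\nabla_V\Theta}$ outside a small set. First let $V\in\fg^{cs}$ or $V\in\fg^{cu}$, and put $h'=h_{A^{\pm\ell}V}$. Take a smooth compactly supported function $\zeta:\mathbb C\to[0,1]$ which vanishes for $|z|\leq1/100$ and equals $1$ for $1/50\leq|z|\leq2$. By \eqref{iter} and \eqref{Usmall},
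$$
\int\zeta(h_V-h'\circ T^{\pm\ell})\,d\mu\lesssim1/n .
$$
Write $\zeta$ as a Fourier integral and apply \eqref{mix}. This shows that the left hand side differs negligibly from $\iint\zeta(h_V(x)-h'(y))\,d\mu(x)d\mu(y)$. Fixing a suitable $y$, we see that $h_V$ is within $1/50$ of a constant outside a small set. So, outside a small set, $\nabla_V\Theta$ lies in an arc of length $1/20$.

For general $V$ write $e^V=e^Xe^W$ with $X\in\fg^u$, $W\in\fg^{cs}$ and $|X|,|W|\lesssim\rho$. Then
\begin{equation}\label{add}
\nabla_V\Theta=(\nabla_X\Theta)^W+\nabla_W\Theta,
\end{equation}
so $\nabla_V\Theta$ lies in an arc of length $1/10$ outside a small set. Let $\psi_V$ be its angle from the midpoint of this arc. Outside a small set this is a Lipschitz function of $h_V$.
\end{proof}

We will use the following consequence of \eqref{scales} three times.
\begin{itemize}
\item[($*$)] Let $h$ be a real function which is constant modulo $2\pi$, with $\|h\|_\infty\lesssim1$ and $|h|\leq1$ outside a small set. Then $h$ is constant outside a small set. Hence $\ip h\chi=o(|t|\rho)$ for uniformly bounded $\chi$ with zero mean.
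\end{itemize}

Define a $1$-form $\beta$ by $\beta(V)=VD^-$ for $V\in\fg^u$ and $\beta(V)=VD^+$ for $V\in\fg^{cs}$. Thus
\begin{equation}\label{beta}
\beta=dD^++\omega_f .
\end{equation}

\begin{lemma}\label{Limit}
For every $V_0\in\fg$ and every test function $\chi$ with zero mean,
$$
(t\rho)^{-1}\ip{\psi_{\rho V_0}}\chi\to\ip{\beta(V_0)}\chi .
$$
\end{lemma}

\begin{proof}
First let $V=\rho V_n$, where $V_n\to V_0$ in $\fg^{cs}$ (upper sign) or in $\fg^u$ (lower sign). Let $\chi_n$ be a translate of $\chi$ by an element tending to the identity. By \eqref{iter}, \eqref{Usmall} and ($*$),
$$
\ip{\psi_V}{\chi_n}=\ip{\psi_{A^{\pm\ell}V}\circ T^{\pm\ell}}{\chi_n}+\ip{U^\pm}{\nabla_{-V}\chi_n}+o(|t|\rho).
$$
The first term on the right is $\lesssim1/n$, by Lemma \ref{Lift} and \eqref{mix}. The contribution of $\eta$ to the second term is $\lesssim\rho n^{-1/2}$. By \eqref{scales} both are $o(|t|\rho)$. Since $\rho^{-1}\nabla_{-V}\chi_n\to-V_0\chi$ in $H^1$, \eqref{mix} now gives
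$$
(t\rho)^{-1}\ip{\psi_V}{\chi_n}\to-\ip{D^\pm}{V_0\chi}=\ip{V_0D^\pm}\chi .
$$

For general $V_0$ write $e^{\rho V_0}=e^{X}e^{W}$ as in \eqref{add}. Then $X/\rho$ and $W/\rho$ converge to the components of $V_0$ in $\fg^u$ and $\fg^{cs}$. By \eqref{add} and ($*$),
$$
\ip{\psi_{\rho V_0}}\chi=\ip{\psi_X}{\chi^{-W}}+\ip{\psi_W}\chi+o(|t|\rho),
$$
and the first part applies to both terms.
\end{proof}

\subsection{The limiting form is closed}
The next lemma is the source of the exponent $\al/2$.

\begin{lemma}\label{Second}
For $X$ in a bounded subset of $\fg$ and all $V\in\fg$, we have $\|\nabla_V\nabla_Xf\|_\infty\leq C(|X||V|)^{\al/2}$.
\end{lemma}

\begin{proof}
Put $V'=\Ad(e^X)V$. For every function $h$,
\begin{equation}\label{comm}
\nabla_V\nabla_Xh=(\nabla_{V'}h)^X-\nabla_Vh .
\end{equation}
Let $\al\leq1$. Then $\nabla_V\nabla_Xf$ is $O(|X|^\al)$ trivially, and it is $O(|V|^\al)$ by \eqref{comm}.

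Let $\al>1$. Then $\nabla_Xf=\int_0^1(Xf)^{sX}ds$ has $C^{\al-1}$ norm $O(|X|)$, which gives the bound $O(|X||V|^{\al-1})$. Also $V\nabla_Xf=(V'f)^X-Vf$ and $|V'-V|\leq C|X||V|$, which gives the bound $O(|V||X|^{\al-1})$.

In both cases take the geometric mean of the two bounds.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{High}]
By \eqref{beta} it suffices to show that $d\beta=0$. The coefficients of $\beta$ and of $d\beta$ vanish on constants, so we only need test functions $\chi$ with zero mean.

Let $Z\in\fg_0$. The first part of the proof of Lemma \ref{Limit} applies to $V=\rho Z$ with either sign. Hence $ZD^+=ZD^-$. So $\beta$ agrees with $dD^-$ on the subalgebra $\fg^{cu}$, and with $dD^+$ on the subalgebra $\fg^{cs}$. Therefore $d\beta$ vanishes on $\fg^{cu}\times\fg^{cu}$ and on $\fg^{cs}\times\fg^{cs}$. It remains to prove that
$$
d\beta(X,Y)=0\qquad\text{for }X\in\fg_\la,\ Y\in\fg_{-\la'},\quad\la,\la'>0.
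$$

Suppose first that $\la\geq\la'$. The distribution $\nabla_XD^-$ is the bounded function
$$
J=\sum_{j\geq1}(\nabla_{A^{-j}X}f)\circ T^{-j},
$$
and the terms with $j>\ell$ have a negligible sum. Put $V=\rho Y$. For $j\leq\ell$, \eqref{growth} gives $|A^{-j}X||A^{-j}V|\lesssim\rho$. So Lemma \ref{Second} and \eqref{scales} give
\begin{equation}\label{Jsmall}
\|t\nabla_VJ\|_\infty\lesssim n^{-\ve\al/4}.
\end{equation}
Next apply \eqref{iter}, with the lower sign, to the fixed vector $X$. The vector $A^{-\ell}X$ is negligible and $g$ is tame. So $\nabla_{A^{-\ell}X}\Theta$ is negligible modulo $2\pi$ outside a small set. Therefore
$$
\nabla_X\Theta=tJ+\eta'\pmod{2\pi},\qquad|\eta'|\leq\pi,\quad\|\eta'\|_2^2\lesssim1/n .
$$
Apply $\nabla_V$ to this identity. By \eqref{comm}, with $V'=\Ad(e^X)V$, the function
$$
(\psi_{V'})^X-\psi_V-t\nabla_VJ-\nabla_V\eta'
$$
is constant modulo $2\pi$. By Lemma \ref{Lift}, \eqref{Jsmall} and Chebyshev's inequality, it satisfies the hypotheses of ($*$). Pair it with $\chi$ and divide by $t\rho$. The last term disappears in the limit, because $|\ip{\eta'}{\nabla_{-V}\chi}|\lesssim\rho n^{-1/2}$. By Lemma \ref{Limit} we get the identity of distributions
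$$
\big(\beta(\Ad(e^X)Y)\big)^X-\beta(Y)=Y\nabla_XD^- .
$$
The first term is the pullback of $\beta$ under $x\mapsto e^Xx$, evaluated on $Y$. Replace $X$ by $sX$ and differentiate at $s=0$. We find that the Lie derivative of $\beta$ along $X$, evaluated on $Y$, equals $Y(XD^-)=Y(\beta(X))$. By Cartan's formula this means that $d\beta(X,Y)=0$.

If $\la<\la'$, exchange the roles of $X$ and $Y$. That is, take $V=\rho X$ and
$$
J=\nabla_YD^+=-\sum_{j\geq0}(\nabla_{A^jY}f)\circ T^j,
$$
and use \eqref{iter} with the upper sign. The same argument gives $d\beta(Y,X)=0$. Thus $f$ is exceptional, which is a contradiction.
\end{proof}

\section{Examples: verification of the assumptions}

\subsection{Proof of Proposition \ref{Exc}}
\begin{lemma}\label{Inv}
Let $\psi$ be a tempered distribution such that $\psi\circ T-\psi$ is constant. Suppose that $Y\psi=0$ for all $Y\in\fg^s$, or for all $Y\in\fg^u$. Then $\psi$ is constant.
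\end{lemma}

\begin{proof}
By symmetry we consider $\fg^s$. Let $\chi$ be a real test function with zero mean, and put $\chi_N=P^s(\chi\circ T^{-N})$. Then $\ip\psi\chi=\ip\psi{\chi_N}$. In \eqref{formula}, take $Y'$ as the variable of integration and differentiate in $V$. Since $A^{-N}$ grows polynomially on $\fg^{cu}$, every $H^k$ norm of $\chi_N$ grows at most polynomially in $N$. By Assumption \ref{Mix}, $\|\chi_N\|_2^2=\ip{\chi\circ T^{-N}}{P^s\chi_N}$ is exponentially small. Integration by parts gives $\|\chi_N\|_{H^k}^2\leq C\|\chi_N\|_2\|\chi_N\|_{H^{2k}}\to0$. Hence $\ip\psi\chi=0$.
\end{proof}

We have $\ip D\chi=\lim n^{-1}\Cov(S_n,\sum_{j<n}\chi\circ T^j)$. So if $\sig=0$, the Cauchy--Schwarz inequality gives $D=0$ and $\omega_f=0$. In general $T^*\omega_f=\omega_f$, because $T$ preserves $D$ and the splitting of $\fg$. Currents compute de Rham cohomology, so a closed $\omega_f$ defines an invariant class. It remains to show that $\sig=0$ if $\omega_f=d\psi$ for a distribution $\psi$.

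We first check that $\psi$ is tempered, which is automatic if $\cX$ is compact. Let $h\in L^2$ be real with zero mean, and put $[h]=\sup_V|V|^{-1}\|\nabla_Vh\|_2$. By \eqref{mix},
$$
\|h\|_2^2=\Cov(h\circ T^j,h\circ T^j)\leq C\theta^j|h\circ T^j|_1|h|_1\leq C\theta^j(\|h\|_2+C_j[h])^2 .
$$
For large $j$ this gives the Poincar\'e inequality $\|h\|_2\leq C[h]$. Let $\tilde\psi$ be the average of $\psi^V$ against a smooth probability density supported near $0\in\fg$. Then $\psi-\tilde\psi$ is tempered, since $\nabla_V\psi=\int_0^1\omega_f(V)^{sV}ds$. The function $\tilde\psi$ is smooth. Its first derivatives are mollified tempered distributions, so they lie in $L^2$. Applying the Poincar\'e inequality to truncations of $\tilde\psi$ shows that $\tilde\psi\in L^2$. So $\psi$ is tempered.

Now $d(\psi\circ T-\psi)=0$, and $\psi$ is annihilated by $\fg^s$. By Lemma \ref{Inv}, $\omega_f=0$. Then $D$ is annihilated by $\fg^u$, and Lemma \ref{Inv} gives $D=0$. Approximating $f$ by test functions in the norm $|\cdot|_{\ga/2}$, we get $\sig^2=\ip Df=0$. \qed

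\subsection{Tori, nilmanifolds and simple groups: proof of Corollary \ref{Three}}
Ergodic automorphisms of tori \cite{Lind} and of compact nilmanifolds \cite{GS} mix H\"older functions exponentially fast. By Sobolev embedding this gives Assumption \ref{Mix}. In both cases $H^1(\cX;\bbR)$ is the first cohomology of the maximal torus factor. Ergodicity excludes the eigenvalue $1$ there.

For any lattice in a noncompact connected simple Lie group with finite center, the matrix coefficients of mean zero $H^k$ functions at $a\in G$ are $O(\|\Ad(a)\|^{-c})$, see \cite{KM}. This gives Assumption \ref{Mix} in case (c), and also in rank one. In higher rank the universal cover of $G$ has property (T), and hence so does its lattice $\pi_1(\cX)$, see \cite{BHV}. So $H^1(\cX;\bbR)=0$. Now apply Proposition \ref{Exc}. \qed

\begin{remark}
In rank one, Theorem \ref{Edge} applies to all $f$ outside a space of dimension at most $\dim H^1(\cX;\bbR)$ modulo observables of zero variance. Such exceptions occur. Let $T$ be the time one map of the geodesic flow of a closed hyperbolic surface. Let $f(x)$ be the integral of a nonzero harmonic $1$-form with integer periods along the orbit from $x$ to $Tx$. Then $\sig>0$, but $e^{2\pi if}=g\circ T/g$ for a smooth $g$, so the conclusion of Theorem \ref{High} fails at $t=2\pi$.
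\end{remark}

\section{Examples: optimality and slowly mixing Anosov flows}
We construct an observable for which the form $\beta$ is closed outside a horseshoe, with periods in $\bbZ[1/M]$ around the pieces of the horseshoe.

\subsection{The observable}
Let $T=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)^m$ act on $\bbT^2$, with $m$ large. In orthonormal eigencoordinates, $T(x_1,x_2)=(\Lambda x_1,\Lambda^{-1}x_2)$. Fix a small closed square $R$, not containing $0$, with sides parallel to the axes. Unstable lines equidistribute, so $TR$ crosses $R$ completely at least $c\Lambda$ times, with $c>0$ independent of $m$. These crossings are the images of disjoint closed strips $R_i\subset R$.

Take an integer $2\leq M\leq c\Lambda/2$ and two disjoint families of $M$ strips. Each family defines a horseshoe. Let $\nu_1,\nu_2$ be the uniform Bernoulli measures on these horseshoes, and put
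$$
\nu=\nu_1-\nu_2,\qquad\al=\frac{2\log M}{\log\Lambda}.
$$
As $m$ and $M$ vary, these $\al$ are dense in $(0,2)$. None of them equals $1$, since $\Lambda$ is irrational.

A \emph{cell of generation $j$} is a set $\bigcap_{k=-j}^{j-1}T^{-k}R_{i_k}$ with all strips in the same family. There are $2M^{2j}$ such cells. They are disjoint closed squares, with side proportional to $\Lambda^{-j}$ and with $\nu$-mass $\pm M^{-2j}$. Hence $|\nu|(B(x,\rho))\leq C\rho^\al$ for all $x$ and $\rho$. So the Littlewood--Paley piece of $\nu$ at frequency $2^k$ is $O(2^{(2-\al)k})$. In other words, $\nu$ belongs to the H\"older--Zygmund space $C^{\al-2}$.

Let $U\in C^\al$ solve $\Delta U=\nu$, and put $\beta_0=\partial_1U\,dx_2-\partial_2U\,dx_1$. Then $d\beta_0=\nu\,dx_1\wedge dx_2$, which is $T$-invariant. So $T^*\beta_0-\beta_0$ is closed. Its coefficients lie in $C^{\al-1}$ and have zero mean. Therefore it equals $df_0$ for some $f_0\in C^\al$.

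Outside the support of $\nu$ the form $\beta_0$ is smooth and closed. Choose a closed topological disc $E$ of area $0.9$ disjoint from $R$, and a smooth function $\psi$ on $\bbT^2$ with $d\psi=\beta_0$ near $E$. Put
$$
\beta=\beta_0-d\psi,\qquad f=f_0-\psi\circ T+\psi-f_0(0).
$$
Then $f\in C^\al$, $f(0)=0$, $df=T^*\beta-\beta$, and $\beta=0$ on $E$. In this section $S_n$ is the Birkhoff sum of $f$, while $D$, $\sig$ and $F_n$ refer to $f-\mu(f)$.

\begin{lemma}
We have $\sig>0$.
\end{lemma}

\begin{proof}
Smooth coboundaries do not change $D$. We have $\partial_1\partial_2f_0=(\partial_1^2U)\circ T-\partial_1^2U$, and $\partial_1\partial_2$ commutes with composition with $T$. So the series for $\partial_1\partial_2D$ telescopes. At a frequency $\xi\neq0$ we have $\xi_1\xi_2\neq0$, and the Fourier coefficient of $(\partial_1^2U)\circ T^N$ is
$$
\hat\nu(\xi)\,\frac{\Lambda^{-2N}\xi_1^2}{\Lambda^{-2N}\xi_1^2+\Lambda^{2N}\xi_2^2}.
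$$
It tends to $0$ as $N\to+\infty$, and to $\hat\nu(\xi)$ as $N\to-\infty$. Hence $\partial_1\partial_2D=-\nu\neq0$. We saw in the proof of Proposition \ref{Exc} that $\sig=0$ forces $D=0$.
\end{proof}

Let $\Omega_j$ be the complement of the cells of generation $j$. It is open and connected. Moreover $\Omega_{j-1}\subset\Omega_j$ and $T\Omega_{j-1}\subset\Omega_j$. For $j\geq2$ put
\begin{equation}\label{tj}
t_j=2\pi|\det(T-I)|M^{2j},\qquad p_j=1-\mu(\Omega_{j-1})\asymp M^{2j}\Lambda^{-2j}\asymp t_j^{1-2/\al}.
\end{equation}

\begin{lemma}\label{Lattice}
If $x,T^nx\in E$ and $T^kx\in\Omega_{j-1}$ for $0\leq k<n$, then $t_jS_n(x)\in2\pi\bbZ$.
\end{lemma}

\begin{proof}
On $\Omega_j$ the form $\beta$ is smooth and closed, and its period around each cell is $\pm M^{-2j}$. So the periods of $M^{2j}\beta$ modulo $1$ define a homomorphism from $H_1(\bbT^2;\bbZ)=\bbZ^2$ to $\bbR/\bbZ$. Since $T^*\beta-\beta$ is exact, a loop in $\Omega_{j-1}$ and its image under $T$ have the same period. So the homomorphism vanishes on $(T-I)\bbZ^2$, which has index $|\det(T-I)|$. Hence all periods of $t_j\beta$ on $\Omega_j$ lie in $2\pi\bbZ$, and
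$$
g(x)=\exp\Big(it_j\int_0^x\beta\Big)
$$
is well defined on $\Omega_j$. On $\Omega_{j-1}$ the functions $g\circ T/g$ and $e^{it_jf}$ have the same logarithmic derivative, and both equal $1$ at $0$. So they coincide. Since $g$ is constant on $E$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{Sharp}}
Let $n=\lfloor0.1/p_j\rfloor$. By Lemma \ref{Lattice}, $S_n\in(2\pi/t_j)\bbZ$ with probability at least $0.7$. By Chebyshev's inequality, $S_n$ lies in an interval of length $C\sqrt n$ with probability at least $0.9$. So $S_n$ has an atom of mass at least $c/(t_j\sqrt n)$. By \eqref{tj} we have $t_j\asymp n^{\al/(2-\al)}$, and hence $t_j\sqrt n\asymp n^{r(\al)/2}$. \qed

\subsection{Proof of Theorem \ref{Flow}}
It suffices to treat the values $\al>1$ constructed above. Consider the mapping torus of $T$, with coordinates $(x,y)\in\bbT^2\times[0,1]$. Let $b$ be a smooth probability density supported in $(1/2,1)$, and let $L$ be a large integer. The vector field
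$$
\big(L+f(x)b(y)\big)^{-1}\partial_y
$$
is of class $C^\al$. Its flow $\cT^\tau$ is a $C^1$ time change of the suspension of $T$, so it is Anosov. It preserves the volume $(L+fb)\,dx\,dy$, which we normalize. Its return time to $\{y=0\}$ is $L+f$.

Suppose that the flow had an eigenfunction with frequency $t\neq0$. Then $g\circ T=e^{it(L+f)}g$ for a measurable $g$ of modulus $1$, and so $|\bbE[g\,e^{itS_n}\,\bar g\circ T^n]|=1$ for all $n$. Approximating $g$ in $L^2$ by smooth functions, we contradict Corollary \ref{Three} and Theorem \ref{High}. So the flow is weakly mixing. A weakly mixing suspension of a Gibbs measure with a H\"older roof is mixing, see \cite{Rat,BR}.

Take a nonzero smooth function $B\geq0$ supported in $E\times(0,1/2)$, and put $v_j=Be^{it_jLy}$. Then $\|v_j\|_{C^k}=O(t_j^k)$ and $\int v_j\to0$. Suppose that $(x,y)$ and $\cT^\tau(x,y)=(T^nx,y')$ both lie in the support of $B$. Then
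$$
L(y'-y)=\tau-nL-S_n(x).
$$
Recall that $t_j\in2\pi\bbZ$. By Lemma \ref{Lattice}, outside a set of measure $O(\tau p_j)$ we therefore have $e^{it_jL(y'-y)}=e^{it_j\tau}$. Hence, for $\tau\geq1$,
$$
\Big|\int\bar v_j\cdot v_j\circ\cT^\tau\Big|\geq\int B\cdot B\circ\cT^\tau-C\tau p_j .
$$
By mixing, the integral on the right tends to $(\int B)^2$ as $\tau\to\infty$. Take $\tau_j=c/p_j$ with $c$ small. Then the covariance of $\bar v_j$ and $v_j\circ\cT^{\tau_j}$ stays bounded away from zero. On the other hand, by \eqref{tj}, $\|v_j\|_{C^k}=O(\tau_j^{k\al/(2-\al)})$ grows only polynomially in $\tau_j$. So no exponential bound can hold. \qed

\end{document}
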